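\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}
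\numberwithin{equation}{section}

\title[A homology sphere theorem]{A homology sphere theorem for $(n-2)$-positive curvature operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed orientable Riemannian manifold of dimension $n$ with $(n-2)$-positive curvature operator is a real homology sphere, as conjectured by Wink. If $n\geq 5$ and the curvature operator is only $(n-2)$-nonnegative, then either the same conclusion holds or the curvature operator is nonnegative.
\end{abstract}

\maketitle

\section*{Introduction}

A classical problem in Riemannian geometry is to determine how much positive curvature forces a closed manifold to have the homology of a sphere. Bochner \cite{Bochner} showed that positive Ricci curvature rules out harmonic $1$-forms. By the work of Berger \cite{Berger} and D.~Meyer \cite{Meyer}, a positive curvature operator rules out harmonic forms in all intermediate degrees, and Gallot--Meyer \cite{GallotMeyer} treated the nonnegative case. Using the Ricci flow, B\"ohm--Wilking \cite{BW} proved that closed manifolds with $2$-positive curvature operator are diffeomorphic to spherical space forms.

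Here the curvature operator $\cR\colon\Lambda^2TM\to\Lambda^2TM$, with eigenvalues $\lambda_1\leq\ldots\leq\lambda_{\binom n2}$, is called $k$-positive if
$\lambda_1+\ldots+\lambda_{\lfloor k\rfloor}+(k-\lfloor k\rfloor)\lambda_{\lfloor k\rfloor+1}>0$,
and $k$-nonnegative if the weak inequality holds.

On the level of homology, $k$ may grow with the dimension. Petersen--Wink \cite{PW} proved that $b_p=0$ for $p\leq\frac n2$ if $\cR$ is $(n-p)$-positive, so that $\lceil\frac n2\rceil$-positivity yields a real homology sphere. By bringing Thorpe's trick \cite{Thorpe} into the Bochner technique, Wink \cite{WinkThorpe} improved this to $\lceil\frac n2\rceil+\eps$ for a small $\eps>0$ and $n\geq6$, and to $4$ in dimension six. In \cite{WinkKaehler} he applied the same idea to $(n-1,1)$-forms on K\"ahler manifolds. The Riemannian results led him to the following statement, which is the second assertion of \cite[Conjecture B]{WinkThorpe}.

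\begin{conjecture*}[Wink]
A closed orientable $n$-dimensional Riemannian manifold with $(n-2)$-positive curvature operator is a real homology sphere.
\end{conjecture*}

The papers just cited cover $n\leq6$. The purpose of this paper is to prove the conjecture in all remaining dimensions.

\begin{maintheorem}\label{ThmSphere}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq4$ with $(n-2)$-positive curvature operator. Then $b_p(M)=0$ for $1\leq p\leq n-1$. In particular, if $M$ is orientable, then it is a real homology sphere.
\end{maintheorem}

There is little room to weaken the assumption. The curvature operator of $S^1\times S^{n-1}$ is $k$-positive for every $k>n-1$, and that of $\mathbb{CP}^2$ is $k$-positive for every $k>2$. Moreover, in each dimension $n-2$ is the largest number for which the curvature term in the Bochner formula has a sign in all degrees, see Example \ref{ExSharp}.

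The borderline case reduces to the well understood class of manifolds with nonnegative curvature operator.

\begin{maintheorem}\label{ThmRigid}
Let $(M,g)$ be a closed connected orientable Riemannian manifold of dimension $n\geq5$ with $(n-2)$-nonnegative curvature operator. Then $M$ is a real homology sphere or $\cR\geq0$.
\end{maintheorem}

Both theorems follow from a pointwise estimate, which also gives an estimation result in the spirit of P.~Li \cite{Li} and Gallot \cite{Gallot}.

\begin{maintheorem}\label{ThmForms}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\geq4$ and let $1\leq p\leq n-1$.
\begin{enumerate}
\item If $\cR$ is $(n-2)$-positive, then every harmonic $p$-form vanishes.
\item If $\cR$ is $(n-2)$-nonnegative, then every harmonic $p$-form is parallel.
\item For $\kappa\leq0$ and $D>0$ there is $C(n,\kappa D^2)>0$ such that the conditions $\lambda_1+\ldots+\lambda_{n-2}\geq(n-2)\kappa$ and $\diam(M)<D$ imply
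\[
b_p(M)\leq\binom np\exp\left(C(n,\kappa D^2)\sqrt{-\kappa D^2p(n-p)}\right).
\]
\end{enumerate}
\end{maintheorem}

\begin{remark*}
The first assertion of \cite[Conjecture B]{WinkThorpe} is stronger. It predicts that $b_p=0$ for $2\leq p\leq n-2$ if $\cR$ is $\frac{p(n-p)}2$-positive. We do not prove that assertion.
\end{remark*}

Let us describe the proof. For a unit $p$-form $\varphi$, the curvature term in the Bochner formula is $\tr(\cR\cA_\varphi)$, where $\cA_\varphi$ is the Gram operator of the action of $\mathfrak{so}(n)$ on $\varphi$. The idea that we take from \cite{WinkKaehler,WinkThorpe} is that, by the Bianchi identity,
\[
\tr(\cR\cA_\varphi)=\tr(\cR(\cA_\varphi+\hat\eta))
\]
for every $4$-form $\eta$. In Theorem \ref{ThmAdjust} we show that $\eta$ can be chosen with
\[
0\leq\cA_\varphi+\hat\eta\leq\frac{p(n-p)}{n-2}\id .
\]
Since $\tr(\cA_\varphi+\hat\eta)=p(n-p)$, this implies Theorem \ref{ThmForms}.

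In \cite{WinkKaehler}, and for $n=6$ in \cite{WinkThorpe}, the form $\eta$ is written down with the help of a normal form for $\varphi$. No such normal form is available in general, and we argue by duality instead. If there is no $\eta$, then some algebraic curvature operator obstructs its existence, and we choose an extremal obstruction. Its first variation under $GL(n)$, a sum of squares, and a double commutator identity combine to an inequality from which the positive part of the curvature operator can be eliminated, see Proposition \ref{PropMain}. We then show that the negative part cannot satisfy this inequality.

These tools have counterparts in the theory of fermionic systems. The sum of squares is a positivity condition for cubic operators of the kind introduced by Erdahl \cite{Erdahl} and used for norm estimates by Hastings--O'Donnell \cite{HO} and Christiansen \cite{Christiansen}. The double commutator is used as in the stability condition of Thouless \cite{Thouless}. Lemma \ref{LemOneBivector} combines the action estimate of \cite{PW} with Yang's bound \cite{Yang} for pair operators. We prove the versions that we need.

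\section{Preliminaries}

Let $V$ be a Euclidean vector space with orthonormal basis $e_1,\ldots,e_n$. We identify forms with multivectors, and the $e_{i_1}\wedge\ldots\wedge e_{i_r}$ with $i_1<\ldots<i_r$ are orthonormal. A skew-symmetric matrix $X$ is identified with $\sum_{i<j}X_{ij}e_i\wedge e_j$, so that $\ip XY=\frac12\tr(X^TY)$ and $|X|^2=\ip XX$. For arbitrary matrices and operators we write $\|M\|^2=\tr(M^TM)$ and $\{M,M'\}=MM'+M'M$.

The notation $S=\sum s_\alpha X_\alpha\otimes X_\alpha$ means $S(Y)=\sum s_\alpha\ip{X_\alpha}YX_\alpha$. We set $\Ric(S)=\sum s_\alpha X_\alpha^TX_\alpha$, and $S=S_+-S_-$ denotes the decomposition into positive and negative part. There is an orthogonal decomposition
\[
\Sym^2(\Lambda^2V)=\Sym^2_B(\Lambda^2V)\oplus\widehat{\Lambda^4V}
\]
into algebraic curvature operators and the operators $\hat\eta$ given by $\ip{\hat\eta(x\wedge y)}{z\wedge w}=\eta(x,y,z,w)$. Let $b$ be the projection onto the second summand. Antisymmetrizing $X_{ij}X_{kl}$ gives
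\begin{equation}\label{EqBianchiMap}
3\,b(S)Y=S(Y)+\sum s_\alpha X_\alpha YX_\alpha .
\end{equation}
In particular, an algebraic curvature operator $\cR=\sum\lambda_\alpha X_\alpha\otimes X_\alpha$ satisfies
\begin{equation}\label{EqBianchi}
\sum\lambda_\alpha X_\alpha YX_\alpha=-\cR(Y).
\end{equation}
The Bianchi identity is invariant under $GL(V)$. Hence for $G\in GL(V)$ the operator
\[
G\cdot\cR=\sum\lambda_\alpha\,(GX_\alpha G^T)\otimes(GX_\alpha G^T)
\]
is again an algebraic curvature operator.

Let $a_i$ be contraction with $e_i$ on $\Lambda V$, so that $a_i^*=e_i\wedge\,$. For a matrix $M$ and $X\in\Lambda^2V$ put
\[
D(M)=\sum_{i,j}M_{ij}a_i^*a_j,\qquad K(M)=D(M)-\tfrac12\tr M,\qquad L_X=X\wedge\ =\sum_{i<j}X_{ij}a_i^*a_j^* .
\]
Then $K(M)^*=K(M^T)$, and $D(X)=K(X)$ is the Lie algebra action of $X\in\mathfrak{so}(V)$. The relations $\{a_i,a_j^*\}=\delta_{ij}$ and $\{a_i,a_j\}=0$ give
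\begin{gather}
[D(X),L_Y]=L_{[X,Y]},\qquad[D(X),L_Y^*]=L^*_{[X,Y]},\qquad[L_X^*,L_Y]=K(YX),\label{EqComm}\\
D(M)^2=D(M^2)+2\sum\nolimits_\xi L_{M\xi M^T}L_\xi^*,\label{EqSquare}
\end{gather}
where $\xi$ runs through any orthonormal basis of $\Lambda^2V$.

\begin{lemma}\label{LemExchange}
Let $\varphi\in\Lambda V$ be a unit vector, let $M,M'$ be matrices and $Z=MM'^T$. If $E_{ij}$ are the matrix units, then
\begin{multline*}
\sum_{i,j}\ip{K(ME_{ij}M^T)\varphi}{K(M'E_{ij}M'^T)\varphi}\\
=\tfrac14\left(\|Z\|^2+(\tr Z)^2\right)-\tfrac12\left(|K(Z)\varphi|^2+|K(Z^T)\varphi|^2\right).
\end{multline*}
\end{lemma}

\begin{proof}
Set $K_{ij}=K(E_{ij})$. Then
\[
\{K_{ij},K_{kl}\}=2a_i^*a_k^*a_la_j+\delta_{jk}a_i^*a_l+\delta_{il}a_k^*a_j-\delta_{ij}a_k^*a_l-\delta_{kl}a_i^*a_j+\tfrac12\delta_{ij}\delta_{kl},
\]
and therefore $\{K_{ij},K_{kl}\}+\{K_{il},K_{kj}\}=\frac12(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj})$. Since the inner product is symmetric, the left hand side of the claim equals $\frac12\sum Z_{il}Z_{jk}\ip{\{K_{ij},K_{kl}\}\varphi}\varphi$. It remains to note that $\sum Z_{il}Z_{jk}\{K_{il},K_{kj}\}=\{K(Z),K(Z^T)\}$.
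\end{proof}

The next lemma shows that a bivector cannot act strongly both by rotation and by multiplication.

\begin{lemma}\label{LemOneBivector}
Let $Y\in\Lambda^2V$ with $|Y|=1$, let $1\leq r\leq n-1$ and $\bar r=\min\{r,n-r\}$. On $\Lambda^rV$ consider $T=\id-\frac1{\bar r}D(Y)^*D(Y)$. Then
\begin{enumerate}
\item $T\geq0$, $K(Y^2)\leq T$ and $K(Y^2)^2\leq T$,
\item $L_YL_Y^*\leq\lfloor\frac r2\rfloor T$ and $L_Y^*L_Y\leq\left(\lfloor\frac r2\rfloor+1\right)T$,
\item if $n\leq9$, then $L_YL_Y^*\leq\frac32T$ and $L_Y^*L_Y\leq\frac32T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Y=\sum_jy_j\omega_j$ with $\omega_j=e_{2j-1}\wedge e_{2j}$ and $1\leq j\leq\lfloor\frac n2\rfloor$. A monomial $e_I$ contains $n_j\in\{0,1,2\}$ of the vectors $e_{2j-1},e_{2j}$. Group the monomials into blocks according to the set $S=\{j\mid n_j=1\}$, the number $k$ of indices with $n_j=2$ and, if $n$ is odd, the presence of $e_n$. The operators $D(Y)$ and $K(Y^2)$ preserve the blocks, while $L_Y$ raises $k$ by one and keeps the other data. Fix a block and let $d=\sum_{j\notin S}y_j^2$.

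On this block $|D(Y)\psi|\leq\sum_{j\in S}|y_j||\psi|$. As $|S|\leq\bar r$, we obtain $D(Y)^*D(Y)\leq\bar r(1-d)$, that is, $T\geq d$. Since $K(Y^2)=\sum y_j^2(1-n_j)$ takes values in $[-d,d]$, part (a) follows.

An element of the block has the form $\psi=\sum_B\psi_B\wedge\bigwedge_{j\in B}\omega_j$, where $B$ runs through the $k$-element subsets of the complement $S^c$. In these coordinates $(L_Y^*\psi)_{B'}=\sum_{j\in S^c\setminus B'}y_j\psi_{B'\cup\{j\}}$. The Cauchy--Schwarz inequality gives $|L_Y^*\psi|^2\leq kd|\psi|^2$. Applying this at level $k+1$ and taking adjoints gives $|L_Y\psi|^2\leq(k+1)d|\psi|^2$. Part (b) follows as $k\leq\lfloor\frac r2\rfloor$.

If $n\leq9$, then $|S^c|\leq4$. For $k=1$ we have $|\sum y_j\psi_j|^2\leq4\sum y_j^2|\psi_j|^2$ and thus
\[
|L_Y\psi|^2=d|\psi|^2-2\sum y_j^2|\psi_j|^2+\Big|\sum y_j\psi_j\Big|^2\leq d|\psi|^2+\tfrac12\Big|\sum y_j\psi_j\Big|^2\leq\tfrac32d|\psi|^2 .
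\]
The case $k=0$ is covered by the previous paragraph. Replacing $B$ by $S^c\setminus B$ shows that $L_Y$ has the same norm at the levels $k$ and $|S^c|-k-1$, which settles $k\geq2$. This proves (c).
\end{proof}

\section{The Lichnerowicz Laplacian on $p$-forms}

A harmonic form $\varphi$ on a Riemannian manifold satisfies
\begin{equation}\label{EqBochner}
\Delta\tfrac12|\varphi|^2=|\nabla\varphi|^2+g(\Ric_L(\varphi),\varphi).
\end{equation}
For $S=\sum s_\alpha X_\alpha\otimes X_\alpha$ set $W_S=\sum s_\alpha D(X_\alpha)^*D(X_\alpha)$. Then $\Ric_L=W_{\cR}$, see \cite{Poor} and \cite[Lemma 9.3.3]{Petersen}. The operator $W_S$ preserves degrees and commutes with the Hodge star, and $W_{\id}=p(n-p)$ on $\Lambda^pV$.

\begin{definition}
For a unit form $\varphi\in\Lambda^pV$ define nonnegative operators $\cA=\cA_\varphi$, $\Gamma$ and $\cB$ on $\Lambda^2V$, identified with their bilinear forms, by
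\begin{gather*}
\cA(X,Y)=\ip{D(X)\varphi}{D(Y)\varphi},\qquad\Gamma(X,Y)=\ip{L_X^*\varphi}{L_Y^*\varphi},\\
\cB(X,Y)=\ip{L_X\varphi}{L_Y\varphi}+\Gamma(X,Y).
\end{gather*}
As in \cite{WinkThorpe}, $\cA$ is called the action operator of $\varphi$.
\end{definition}

Note that $\ip{W_S\varphi}\varphi=\tr(S\cA)$ and $\tr\Gamma=\binom p2$.

\begin{proposition}\label{PropAB}
We have $\cA+\cB=\id+6\,b(\Gamma)$. In particular, $\tr(\cR(\cA+\cB))=\tr\cR$ for every algebraic curvature operator $\cR$.
\end{proposition}

\begin{proof}
By \eqref{EqSquare} and \eqref{EqComm},
\begin{align*}
\cA(X,X)&=-\ip{D(X^2)\varphi}\varphi+2\sum\nolimits_\xi\Gamma(X\xi X,\xi),\\
\cB(X,X)&=\ip{D(X^2)\varphi}\varphi+|X|^2+2\,\Gamma(X,X).
\end{align*}
By \eqref{EqBianchiMap} the sum equals $|X|^2+6\tr(\Gamma\,b(X\otimes X))=|X|^2+6\ip{b(\Gamma)X}X$.
\end{proof}

The following is a version of the criterion in \cite[Theorem 2.7]{WinkThorpe}.

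\begin{proposition}\label{PropDual}
Let $\gamma\geq0$. There is $\eta\in\Lambda^4V$ with $0\leq\cA+\hat\eta\leq\gamma\id$ if and only if $\tr(\cR\cA)\geq-\gamma\tr\cR_-$ for every algebraic curvature operator $\cR$.
\end{proposition}

\begin{proof}
The minimum of $\tr(\cR C)$ over the compact convex set $\{0\leq C\leq\gamma\id\}$ is $-\gamma\tr\cR_-$. This set misses the affine subspace $\cA+\widehat{\Lambda^4V}$ if and only if the two are strictly separated by a linear functional. Such a functional vanishes on $\widehat{\Lambda^4V}$, so it is given by an algebraic curvature operator.
\end{proof}

For the rest of this section let $\cR=\sum\lambda_\alpha X_\alpha\otimes X_\alpha$ be an algebraic curvature operator with orthonormal eigenbasis $\{X_\alpha\}$, and write $\Ric=\Ric(\cR)$. Define a symmetric matrix $\Omega$ by
\begin{equation}\label{EqOmega}
\sum\lambda_\alpha\,\cA(\{h,X_\alpha\},X_\alpha)=-\tr(h\Omega)\quad\text{for all symmetric matrices }h .
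\end{equation}
Applying Proposition \ref{PropAB} to $e^{sh}\cdot\cR$ and differentiating at $s=0$, we find
\begin{equation}\label{EqOmegaB}
\sum\lambda_\alpha\,\cB(\{h,X_\alpha\},X_\alpha)=\tr(h(\Ric+\Omega)).
\end{equation}

\begin{proposition}\label{PropCubic}
We have
$\tr((\Ric+\Omega)\Omega)\leq-\frac12\sum_{\alpha,\beta}\lambda_\alpha\lambda_\beta|D([X_\alpha,X_\beta])\varphi|^2$.
\end{proposition}

\begin{proof}
Let $c(v)=\sum v_i(a_i+a_i^*)$. For $\psi,\psi'\in\Lambda^pV$ and matrices $M,M'$,
\begin{equation}\label{EqClifford}
\sum_i\ip{c(Me_i)\psi}{c(M'e_i)\psi'}=\tr(MM'^T)\ip\psi{\psi'}+\ip\psi{D(MM'^T-M'M^T)\psi'} .
\end{equation}
Set $F_i=\sum_\alpha\lambda_\alpha c(X_\alpha e_i)D(X_\alpha)\varphi$. Then \eqref{EqClifford} gives
\[
\sum_i|F_i|^2=2\sum_\alpha\lambda_\alpha^2\cA(X_\alpha,X_\alpha)-\sum_{\alpha,\beta}\lambda_\alpha\lambda_\beta\ip{D(X_\alpha)\varphi}{D([X_\alpha,X_\beta])D(X_\beta)\varphi}.
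\]
The operator identity $ABC-CBA=[A,B]C+B[A,C]+[B,C]A$ and the skew-symmetry of the action show that
\[
2\ip{D(X)\varphi}{D(Z)D(Y)\varphi}=\cA([X,Z],Y)+\cA(Z,[X,Y])+\cA([Z,Y],X).
\]
We use this with $Z=[X,Y]$. By \eqref{EqBianchi}, $\sum_\alpha\lambda_\alpha[X_\alpha,[X_\alpha,X_\beta]]=-\{\Ric,X_\beta\}+2\lambda_\beta X_\beta$. Hence the terms with $\lambda_\alpha^2$ cancel, and \eqref{EqOmega} yields
\[
\sum_i|F_i|^2=-\tr(\Ric\Omega)-\tfrac12\sum_{\alpha,\beta}\lambda_\alpha\lambda_\beta|D([X_\alpha,X_\beta])\varphi|^2 .
\]
Again by \eqref{EqClifford} and \eqref{EqOmega},
\[
\sum_i\ip{c(\Omega e_i)\varphi}{F_i}=\sum_\alpha\lambda_\alpha\cA(\{\Omega,X_\alpha\},X_\alpha)=-\|\Omega\|^2 .
\]
The claim now follows from $0\leq\sum_i|F_i+c(\Omega e_i)\varphi|^2=\sum_i|F_i|^2-\|\Omega\|^2$.
\end{proof}

\begin{proposition}\label{PropCommutator}
Suppose that $W_{\cR}\varphi=E\varphi$. For $Y\in\Lambda^2V$ and $O_Y=L_Y-L_Y^*$,
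\begin{multline*}
2\ip{(W_{\cR}-E)O_Y\varphi}{O_Y\varphi}=2\tr((\Ric+\Omega)Y^TY)\\
-\sum_\alpha\lambda_\alpha\left(|D([X_\alpha,Y])\varphi|^2+|K(\{X_\alpha,Y\})\varphi|^2\right).
\end{multline*}
\end{proposition}

\begin{proof}
We drop the index $\alpha$ and put $X'=[Y,X]$ and $X''=[Y,X']$. The operator $O_Y$ is skew-symmetric, and \eqref{EqComm} gives $[O_Y,D(X)]=O_{X'}$ and $[O_Y,O_{X'}]=D(X'')$. The left hand side is therefore
\[
\ip{[O_Y,[O_Y,W_{\cR}]]\varphi}\varphi=2\sum\lambda\left(\cA(X'',X)+\cB(X',X')\right).
\]
By Proposition \ref{PropAB}, the function $s\mapsto\tr((e^{sY}\cdot\cR)(\cA+\cB))$ is constant. Its second derivative shows that the last expression equals $-2\sum\lambda(\cB(X'',X)+\cA(X',X'))$. Since $X''=-\{Y^TY,X\}+2YXY^T$, equation \eqref{EqOmegaB} turns this into
\[
2\tr((\Ric+\Omega)Y^TY)-4\sum\lambda\,\cB(YXY^T,X)-2\sum\lambda|D([X,Y])\varphi|^2 .
\]
It remains to prove that
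\begin{equation}\label{EqCrossing}
4\sum\lambda\,\cB(YXY^T,X)=\sum\lambda\left(|K(\{X,Y\})\varphi|^2-|D([X,Y])\varphi|^2\right).
\end{equation}
The right hand side is $4\sum\lambda\ip{K(YX)^2\varphi}\varphi$. Let $M=Y\cR(Y)$, a product of matrices. From \eqref{EqBianchi} and $\tr(YX)=-2\ip XY$ we obtain
\begin{gather*}
\sum\lambda(YX)^2=-M,\qquad\sum\lambda\tr(YX)\,YX=-2M,\\
\sum\lambda(YX)\xi(YX)^T=Y\cR(\xi)Y^T .
\end{gather*}
Thus \eqref{EqSquare} gives $\sum\lambda K(YX)^2=K(M)+2\sum\lambda L_{YXY^T}L_X^*$. Finally, \eqref{EqComm} and \eqref{EqBianchi} show that $K(M)=\sum\lambda[L_X^*,L_{YXY^T}]$. Hence $\sum\lambda K(YX)^2=\sum\lambda\{L_X^*,L_{YXY^T}\}$, which implies \eqref{EqCrossing}.
\end{proof}

\section{The action operator on $p$-forms}

Set $f(r)=\frac{r(n-r)}{n-2}$. This section is devoted to the following result.

\begin{theorem}\label{ThmAdjust}
Let $n\geq4$. For every unit form $\varphi\in\Lambda^pV$ there is $\eta\in\Lambda^4V$ such that
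\[
0\leq\cA_\varphi+\hat\eta\leq f(p)\id .
\]
\end{theorem}

If $\min\{p,n-p\}\leq2$, then $\eta=0$ works by Lemma \ref{LemOneBivector} (a). For $3$-forms in dimension six, Wink \cite[Theorem E and its proof]{WinkThorpe} constructed $\eta$ with $0\leq\cA_\varphi+\hat\eta\leq2\id$, and $2<f(3)$. From now on we assume that $n\geq7$ and that the theorem fails in dimension $n$.

We first choose an extremal obstruction. By Proposition \ref{PropDual}, for small $\mu>0$ the supremum $\sigma$ of
\[
-\ip{W_{\cR}\varphi}\varphi-\mu\tr\cR_+-f(r)
\]
is positive. The supremum is taken over $0\leq r\leq n$, unit forms $\varphi\in\Lambda^rV$ and algebraic curvature operators with $\tr\cR_-=1$. Since $-W_{\cR}\leq W_{\cR_-}\leq\min\{r,n-r\}$, positive values occur only for $\tr\cR_+\leq n/\mu$ and $3\leq r\leq n-3$. Hence the supremum is attained, say at $(p,\varphi,\cR)$. Using the Hodge star, we may assume $3\leq p\leq q:=n-p$.

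Write $P=\cR_+$, $N=\cR_-$, $\gamma=f(p)+\sigma$ and $E=-\gamma-\mu\tr P$. Then $W_{\cR}\varphi=E\varphi$, and on $\Lambda^rV$ we have the two lower bounds
\begin{equation}\label{EqTwoBounds}
W_{\cR}-E\geq f(p)-f(r)\qquad\text{and}\qquad W_{\cR}-E\geq f(p)-W_N .
\end{equation}
The first expresses maximality and the second follows from $W_P\geq0$. In particular,
\begin{equation}\label{EqWN}
\ip{W_N\varphi}\varphi\geq f(p).
\end{equation}
We will use the constants
\[
\eps=1-\frac{f(p)}p=\frac{p-2}{n-2}\qquad\text{and}\qquad t=f(p)-2=(q-2)\eps .
\]

Write $N=\sum_aY_a\otimes Y_a$ with nonzero, mutually orthogonal $Y_a$, so that $\sum|Y_a|^2=1$. Let $\rho=\Ric(P)$, $\nu=\Ric(N)$ and $L_a=L_{Y_a}$, and define
\begin{gather*}
u=\tr(\rho\nu),\qquad w=\tr(\nu^2),\qquad\tau=\sum_a|Y_a|^4,\qquad e=\sum_{a,b}|[Y_a,Y_b]|^2,\\
x=\sum_{a,b}|D([Y_a,Y_b])\varphi|^2,\qquad y=\sum_{a,b}|K(\{Y_a,Y_b\})\varphi|^2,\\
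Q_+=\sum_a\ip{(W_{\cR}-E)L_a\varphi}{L_a\varphi},\qquad Q_-=\sum_a\ip{(W_{\cR}-E)L_a^*\varphi}{L_a^*\varphi}.
\end{gather*}
Set $Q=2Q_++2Q_-$. Note that $w\geq\frac4n$, because $\tr\nu=2$, and that
\begin{equation}\label{EqXY}
x+y=4\sum_{a,b}|K(Y_aY_b)\varphi|^2 .
\end{equation}

\begin{proposition}\label{PropMain}
The extremal obstruction satisfies
\[
t\left(u+(t+1)w\right)+Q\leq y+\tfrac12x .
\]
\end{proposition}

\begin{proof}
By maximality and homogeneity, $\tr(\cR'\cA)+\mu\tr\cR'_++\gamma\tr\cR'_-\geq0$ for all algebraic curvature operators $\cR'$. Let $h$ be symmetric and apply this to $\cR'=e^{sh}\cdot P-e^{sh}\cdot N$. As $\tr\cR'_+\leq\tr(e^{sh}\cdot P)$ and $\tr\cR'_-\leq\tr(e^{sh}\cdot N)$, the function
\[
s\mapsto\tr((e^{sh}\cdot\cR)\cA)+\mu\tr(e^{sh}\cdot P)+\gamma\tr(e^{sh}\cdot N)
\]
is nonnegative. It vanishes at $s=0$, and so does its derivative. By \eqref{EqOmega} this means that $\Omega=\mu\rho+\gamma\nu$.

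Write $P=\sum_iZ_i\otimes Z_i$ and $x'=\sum_{i,a}|D([Z_i,Y_a])\varphi|^2$. After discarding the terms that are quadratic in $P$, Proposition \ref{PropCubic} gives
\[
\tr((\Ric+\Omega)\Omega)\leq x'-\tfrac12x .
\]
Now sum Proposition \ref{PropCommutator} over $Y=Y_a$. The forms $L_a\varphi$ and $L_a^*\varphi$ have different degrees, so the left hand side is $Q$. Discarding the terms $|K(\{Z_i,Y_a\})\varphi|^2$, we obtain
\[
Q\leq2\tr((\Ric+\Omega)\nu)-x'+x+y .
\]
Adding the two inequalities eliminates $x'$ and leaves
\[
\tr\left[\left((1+\mu)\rho+(\gamma-1)\nu\right)\left(\mu\rho+(\gamma-2)\nu\right)\right]+Q\leq y+\tfrac12x .
\]
The claim follows, since $\rho,\nu\geq0$ and $\gamma-2\geq t>0$.
\end{proof}

To estimate the terms in Proposition \ref{PropMain}, we introduce $G_+=\sum_aL_a^*L_a$ and $G_-=\sum_aL_aL_a^*$, together with
\[
m_\pm=\ip{G_\pm\varphi}\varphi,\qquad I_+=\sum_{a,b}|L_b^*L_a\varphi|^2,\qquad I_-=\sum_{a,b}|L_aL_b^*\varphi|^2 .
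\]
By \eqref{EqComm} we have $G_+-G_-=-K(\nu)$.

\begin{lemma}\label{LemEstimates}
The following hold.
\begin{enumerate}
\item $u\geq6\|b(N)\|^2=2\tau-w+e$.
\item $x\leq pe$, $\;y\leq4\eps$, $\;|K(\nu)\varphi|^2\leq\eps$ and $m_+-m_-\leq\eps$.
\item $x+y\leq4\tau+w-4\Sigma$, where $\Sigma=(t+\frac32)^2/(pq+\frac n4)\geq(t+\frac34)/n$.
\item $x+y=4(I_++I_-)-8\ip{G_+\varphi}{G_-\varphi}$ and $x+y\leq8(I_++I_-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{EqBianchiMap}, $6\|b(N)\|^2=6\tr(b(N)N)=2\tau-\sum_{a,b}\tr((Y_aY_b)^2)$. Moreover, $e=w-\sum_{a,b}\tr((Y_aY_b)^2)$, which gives the equality. Since $b(N)=b(P)$ and $PN=0$, we also have
\[
6\|b(N)\|^2=6\tr(b(P)N)=-\sum_{i,a}\tr((Z_iY_a)^2)\leq\sum_{i,a}\|Z_iY_a\|^2=u .
\]

(b) The bound for $x$ is $\cA\leq p\id$. By Lemma \ref{LemOneBivector} (a) and \eqref{EqWN},
\[
m_+-m_-=\sum_a\ip{K(Y_a^2)\varphi}\varphi\leq1-\tfrac1p\ip{W_N\varphi}\varphi\leq\eps .
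\]
Put $k_a=K(Y_a^2)\varphi$ and $k_{ab}=K(\{Y_a,Y_b\})\varphi$. Apply $K(Y^2)^2\leq T$ first to each $Y=Y_a/|Y_a|$, and then to the unit bivectors $Y=\sum\pm Y_a$, averaging over all signs. This gives
\[
\sum_a\frac{|k_a|^2}{|Y_a|^2}\leq\eps\qquad\text{and}\qquad\Big|\sum_ak_a\Big|^2+\sum_{a<b}|k_{ab}|^2\leq\eps .
\]
In particular, $|K(\nu)\varphi|^2=|\sum k_a|^2\leq\eps$. From $-2\ip{k_a}{k_b}\leq\frac{|Y_b|^2}{|Y_a|^2}|k_a|^2+\frac{|Y_a|^2}{|Y_b|^2}|k_b|^2$ we obtain $2\sum|k_a|^2-|\sum k_a|^2\leq\sum|k_a|^2/|Y_a|^2\leq\eps$. Therefore
\[
y=4\sum_a|k_a|^2+2\sum_{a<b}|k_{ab}|^2\leq4\sum_a|k_a|^2-2\Big|\sum_ak_a\Big|^2+2\eps\leq4\eps .
\]

(c) Let $\chi_{ij}=K(E_{ij})\varphi$ and $\psi_{ij}=\sum_aK(Y_aE_{ij}Y_a^T)\varphi$. Lemma \ref{LemExchange} and \eqref{EqXY} give
\begin{gather*}
\sum|\chi_{ij}|^2=pq+\tfrac n4,\qquad\sum\ip{\chi_{ij}}{\psi_{ij}}=\tfrac12-\ip{W_N\varphi}\varphi,\\
\sum|\psi_{ij}|^2=\tau+\tfrac14w-\tfrac14(x+y).
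\end{gather*}
By the Cauchy--Schwarz inequality and \eqref{EqWN}, $\sum|\psi_{ij}|^2\geq\Sigma$. The lower bound for $\Sigma$ follows from $pq+\frac n4\leq n(t+\frac94)$.

(d) By \eqref{EqComm}, $K(Y_aY_b)\varphi=L_b^*L_a\varphi-L_aL_b^*\varphi$. Since $L_a$ and $L_b$ commute, we have $\sum_{a,b}\ip{L_b^*L_a\varphi}{L_aL_b^*\varphi}=\ip{G_+\varphi}{G_-\varphi}$. Both claims now follow from \eqref{EqXY}.
\end{proof}

\begin{lemma}\label{LemQ}
Let $\delta=f(p+2)-f(p)=\frac{2(q-p-2)}{n-2}$ and $\delta_+=\max\{\delta,0\}$.
\begin{enumerate}
\item $Q_+\geq-\delta m_+$ and $Q\geq-2\delta_+\eps$.
\item Let $s=\min\{p+2,q-2\}$. If $n\leq9$ and $g=\frac32$, or if $p=3$ and $g=2$, then
\[
Q_+\geq(f(p)-s)m_++\tfrac sgI_+\qquad\text{and}\qquad I_+\leq gm_+ .
\]
\item If $n\leq9$ and $g=\frac32$, or if $p=3$ and $g=1$, then
\[
Q_-\geq(f(p)-p+2)m_-+\tfrac{p-2}gI_-\qquad\text{and}\qquad I_-\leq gm_- .
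\]
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in \eqref{EqTwoBounds} gives $Q_+\geq-\delta m_+$ and $Q_-\geq\frac{2(q-p+2)}{n-2}m_-\geq\delta_+m_-$. Together with $m_+-m_-\leq\eps$ this proves (a).

Summing Lemma \ref{LemOneBivector} over the $Y_a$, we find $G_-\leq g(1-\frac1sW_N)$ on $\Lambda^{p+2}V$. Hence $G_-\leq g$, and the second bound in \eqref{EqTwoBounds} gives $W_{\cR}-E\geq f(p)-s+\frac sgG_-$. Evaluating on the forms $L_a\varphi$ proves (b). Part (c) follows in the same way from $G_+\leq g(1-\frac1{p-2}W_N)$ on $\Lambda^{p-2}V$.
\end{proof}

\begin{proposition}\label{PropHigh}
The degree of the extremal obstruction cannot be $p\geq4$.
\end{proposition}

\begin{proof}
Suppose that $p\geq4$. The number $t=\frac{(p-2)(q-2)}{p+q-2}$ is increasing in $p$ and $q$. It equals $\frac23$ for $(p,q)=(4,4)$ and $\frac67$ for $(p,q)=(4,5)$, and $t\geq1$ otherwise. Let $\theta=\min\{1,\frac t2\}$. By Lemma \ref{LemEstimates} (a) and (c),
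\[
t(u+(t+1)w)\geq4\theta\tau+te+t^2w\geq\theta(x+y)+te+(t^2-\theta)w+4\theta\Sigma .
\]
Moreover, $(\frac12-\theta)x\leq te$. This is clear if $t\geq1$. In the two other cases it follows from $x\leq4e$ and $t\geq\frac23$. As $t^2\geq\theta$ and $w\geq\frac4n$, Proposition \ref{PropMain} yields
\begin{equation}\label{EqHigh}
\tfrac4n(t^2-\theta)+4\theta\Sigma\leq(1-\theta)y-Q .
\end{equation}
We show that \eqref{EqHigh} fails, using $y\leq4\eps$ throughout.

\emph{Case 1: $t\geq2$.} The left hand side is at least $\frac{3t^2}n\geq\frac{6(q-2)}n\eps$. The right hand side is at most $2\delta_+\eps<\frac{4(q-2)}{n-2}\eps$. This is impossible, since $n\geq6$.

\emph{Case 2: $1\leq t<2$.} Insert $\Sigma\geq(t+\frac34)/n$ and $Q\geq-2\delta_+\eps$, and divide by $\eps$ to obtain
\[
\frac{q-2}n\left(6t-\frac12\right)\leq4-2t+2\delta_+ .
\]
If $p=4$, then $n\geq10$. The right hand side equals $2t$, while the left hand side is at least $\frac25\cdot\frac{11}2t>2t$. If $(p,q)=(5,5)$, the inequality reads $\frac{15}8\leq\frac74$. Since $t<2$ is equivalent to $(p-4)(q-4)<8$, the only other possibilities are $p=5$, $6\leq q\leq11$ and $p=6$, $q\in\{6,7\}$. For these, $t\geq\frac43$, $\frac{q-2}n\geq\frac13$ and $2\delta_+\leq\frac87$. We arrive at $\frac52\leq\frac43+\frac87$, which is false.

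\emph{Case 3: $(p,q)=(4,4)$.} Here $f(p)=\frac83$ and $\theta=\eps=\frac13$. Lemma \ref{LemQ} (b) and (c) give $Q_\pm\geq\frac23m_\pm+\frac43I_\pm\geq\frac{16}9I_\pm$. Hence $Q\geq\frac49y$ by Lemma \ref{LemEstimates} (d). The right hand side of \eqref{EqHigh} is at most $\frac8{27}$, whereas $4\theta\Sigma=\frac{169}{486}>\frac8{27}$.

\emph{Case 4: $(p,q)=(4,5)$.} Here $f(p)=\frac{20}7$, $\theta=\frac37$ and $\eps=\frac27$. Lemma \ref{LemQ} gives $Q_+\geq\frac27m_+$ and $Q_+\geq-\frac17m_++2I_+$. Combining these with weights $\frac13$ and $\frac23$, we get $Q_+\geq\frac43I_+$. Also $Q_-\geq\frac43I_-$, so that $Q\geq\frac13y$. The right hand side of \eqref{EqHigh} is at most $\frac{40}{147}$, whereas $4\theta\Sigma\geq\frac{45}{147}$.
\end{proof}

For $3$-forms the constant $t$ is too small for this argument. Instead, we absorb $x$ into $Q$ and bound $u$ from below directly.

\begin{proposition}\label{PropThree}
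The degree of the extremal obstruction cannot be $p=3$.
\end{proposition}

\begin{proof}
Suppose that $p=3$. Then $\eps=\frac1{n-2}$, $f(3)=3-3\eps$ and $t=1-3\eps=(n-5)\eps$.

Lemma \ref{LemOneBivector} (b) shows that $L_YL_Y^*+L_Y^*L_Y\leq3T$ on $\Lambda^3V$, that is, $\cA+\cB\leq3\id$. By Proposition \ref{PropAB}, $6\|b(\Gamma)\|^2=\tr((\cA+\cB-\id)\Gamma)\leq2\tr\Gamma=6$. Together with \eqref{EqWN} this gives
\[
t+1\leq\tr((\cA+\cB-\id)N)=6\tr(b(\Gamma)b(N))\leq6\|b(N)\| .
\]
Hence $u\geq\frac16(t+1)^2$ by Lemma \ref{LemEstimates} (a), and Proposition \ref{PropMain} implies
\begin{equation}\label{EqLower}
y+\tfrac12x-Q\geq A_n\eps,\qquad\text{where }A_n=(n-5)(t+1)\left(\frac{t+1}6+\frac4n\right).
\end{equation}

For an upper bound, suppose that
\begin{equation}\label{EqQplus}
Q_+\geq2\alpha I_+-\ell m_+
\end{equation}
with $\frac12\leq\alpha\leq1$, $\ell\geq0$ and $\beta:=2f(3)-2\ell-4\alpha\geq0$. Let $z=|G_-\varphi|$. Since $0\leq G_-\leq1$ on $\Lambda^3V$, we have $z^2\leq m_-$. From $G_+=G_--K(\nu)$ and Lemma \ref{LemEstimates} (b) we get $\ip{G_+\varphi}{G_-\varphi}\geq z^2-z\sqrt\eps$. Thus Lemma \ref{LemEstimates} (b), (d) and Lemma \ref{LemQ} (c) with $g=1$ give
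\begin{align*}
y+\tfrac12x&\leq(1-\alpha)y+\alpha(x+y)\leq4(1-\alpha)\eps+4\alpha(I_++I_-)-8\alpha(z^2-z\sqrt\eps),\\
Q&\geq4\alpha I_+-2\ell(m_-+\eps)+2(f(3)-1)m_-+2I_- .
\end{align*}
Subtract and use $I_-\leq m_-$ and then $z^2\leq m_-$ to find
\[
y+\tfrac12x-Q\leq(4-4\alpha+2\ell)\eps-(8\alpha+\beta)z^2+8\alpha z\sqrt\eps .
\]
Maximizing over $z$, we conclude that
\begin{equation}\label{EqUpper}
y+\tfrac12x-Q\leq B_n\eps,\qquad\text{where }B_n=4-4\alpha+2\ell+\frac{16\alpha^2}{8\alpha+\beta}.
\end{equation}

We obtain \eqref{EqQplus} from Lemma \ref{LemQ} (a) and (b) as follows.
\begin{itemize}
\item If $n=7$, then $Q_+\geq\frac25m_++\frac43I_+\geq\frac85I_+$.
\item If $n=8$, combine $Q_+\geq-\frac12m_++2I_+$ and $Q_+\geq0$ with equal weights.
\item If $n=9$, combine $Q_+\geq-\frac{10}7m_++\frac83I_+$ and $Q_+\geq-\frac27m_+$ with weights $\frac38$ and $\frac58$.
\item If $n\geq10$, combine $Q_+\geq-(2+3\eps)m_++\frac52I_+$ and $Q_+\geq-(2-12\eps)m_+$ with weights $\frac25$ and $\frac35$. This gives $\alpha=\frac12$, $\ell=2-6\eps$ and $\beta=6\eps$.
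\end{itemize}
The resulting values are listed below. For the last row, note that $A_n$ is increasing in $n$.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|ccc|cc}
n&\alpha&\ell&\beta&B_n&A_n\\\hline
7&4/5&0&8/5&<2.09&>2.25\\
8&1/2&1/4&5/2&<3.12&>3.37\\
9&1/2&5/7&12/7&<4.13&>4.43\\
10&1/2&5/4&3/4&<5.35&>5.45\\
11&1/2&4/3&2/3&<5.53&>6.41\\
\geq12&1/2&2-6\eps&6\eps&<7&>7.33
\end{array}
\]
In all cases $B_n<A_n$, so \eqref{EqLower} contradicts \eqref{EqUpper}.
\end{proof}

Propositions \ref{PropHigh} and \ref{PropThree} show that there is no extremal obstruction. This proves Theorem \ref{ThmAdjust}.

\begin{proof}[Proof of Theorem \ref{ThmForms}]
Let $\varphi$ be a unit $p$-form at a point of $M$, and let $C=\cA_\varphi+\hat\eta$ be as in Theorem \ref{ThmAdjust}. Then $\tr C=p(n-p)=(n-2)f(p)$. With $\lambda=\lambda_{n-2}$ we obtain
\begin{align*}
g(\Ric_L(\varphi),\varphi)&=\tr(\cR C)=\lambda\tr C+\tr((\cR-\lambda\id)C)\\
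&\geq(n-2)f(p)\lambda-f(p)\sum_{\alpha=1}^{n-2}(\lambda-\lambda_\alpha)=\frac{p(n-p)}{n-2}(\lambda_1+\ldots+\lambda_{n-2}).
\end{align*}
Parts (a) and (b) follow from \eqref{EqBochner} and the maximum principle.

Under the assumption of (c), the estimate says that $\Ric_L\geq p(n-p)\kappa$ on $p$-forms. For $p=1$ this is $\Ric\geq(n-1)\kappa$. By the theorem of P.~Li and Gallot, in the form of \cite[Theorem 1.9]{PW}, these two lower bounds and the diameter bound imply the stated estimate for the dimension of the space of harmonic $p$-forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSphere}]
This follows from Theorem \ref{ThmForms} (a) and the Hodge theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRigid}]
If $M$ is not a real homology sphere, then Theorem \ref{ThmForms} (b) provides a nonzero parallel $p$-form with $1\leq p\leq n-1$. At each point, the image of $\cR$ lies in the Lie algebra of the stabilizer of this form, which is a proper closed subgroup of $SO(n)$. For $n\neq4$ such a subgroup has codimension at least $n-1$, see \cite{MS}. Hence $\dim\ker\cR\geq n-1$. If $\lambda_1<0$ at some point, then $(n-2)$-nonnegativity forces $\lambda_{n-2}>0$, and so $\dim\ker\cR\leq n-4$ there. Therefore $\cR\geq0$.
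\end{proof}

\section{Examples}

Example \ref{ExSharp} shows that $n-2$ cannot be increased in the pointwise estimate, and Example \ref{ExVolume} shows that the $4$-form in Theorem \ref{ThmAdjust} is needed in every degree $3\leq p\leq\frac n2$. Both are based on forms considered in \cite{PW,WinkThorpe}.

\begin{example}\label{ExSharp}
Let $n\geq4$ and
\[
X=\tfrac1{\sqrt2}(e_1\wedge e_2+e_3\wedge e_4),\qquad Y=\tfrac1{\sqrt2}(e_1\wedge e_3+e_4\wedge e_2).
\]
Since $X\wedge X=Y\wedge Y$, the operator $\cR=\id+k(X\otimes X-Y\otimes Y)$ satisfies the Bianchi identity. Its eigenvalues are $1-k,1,\ldots,1,1+k$, so it is $k$-nonnegative for $1\leq k\leq n-1$. The $2$-form $\varphi=X$ has $D(X)\varphi=0$ and $|D(Y)\varphi|^2=2$. Hence
\[
g(\Ric_L(\varphi),\varphi)=2(n-2)-2k,
\]
which is negative as soon as $k>n-2$.
\end{example}

\begin{example}\label{ExVolume}
Let $3\leq p\leq\frac n2$, let $\varphi$ be the normalized real part of the complex volume form of $\mathbb C^p\subseteq V$, and let $Y$ be the K\"ahler form of $\mathbb C^p$, scaled to unit length. Then $\cA_\varphi(Y,Y)=p>f(p)$. Thus the uncorrected action operator violates the upper bound in Theorem \ref{ThmAdjust}. For $n=2p$ it does so by the factor $2-\frac2p$.
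\end{example}

\end{document}
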